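\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\Oscr{\mathcal O}
\def\Rscr{\mathcal R}
\def\Bscr{\mathcal B}
\def\Mbar{\overline{\mathcal M}}
\def\Mat{\operatorname{Mat}}
\def\Frac{\operatorname{Frac}}
\def\diag{\operatorname{diag}}
\def\Spec{\operatorname{Spec}}
\def\SL{\operatorname{SL}}
\def\ch{\operatorname{ch}}

\title{Contiguity and finite generation for Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quantum cohomology of a toric Calabi--Yau variety is governed by a GKZ system. We show that one feature of this system, its contiguity relation, exists for every Calabi--Yau variety with a contracting $\CC^\ast$-action: the big equivariant quantum cohomology is an isomonodromic deformation of a rational difference equation of bounded degree. In the semisimple case we deduce that the Gromov--Witten classes of all genera have coefficients in a single finitely generated differential ring. No mirror theorem is used. The result applies in every dimension, to actions with isolated fixed points, to local del Pezzo surfaces and to $[\CC^n/G]$ for every finite $G\subset\SL_n$.
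\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Mirror symmetry attaches to a Calabi--Yau variety $X$ a finite dimensional space, the stringy K\"ahler moduli space (SKMS), together with a system of algebraic differential equations. The Gromov--Witten invariants of $X$ should be read off from its solutions, and its monodromy should come from autoequivalences of the derived category. For toric $X$ this is a GKZ hypergeometric system. In the quasi-symmetric case \v{S}penko and Van den Bergh \cite{SVdB} computed its monodromy and categorified it by a perverse schober.

For a variety with no known mirror there is a more basic problem. The quantum connection always exists, but its coefficients are formal power series, and it is not clear that they obey any finite system of algebraic differential equations.

\medskip

In this paper we construct such a system for Calabi--Yau varieties with a contracting $\CC^\ast$-action and semisimple equivariant quantum cohomology. It controls the invariants of all genera, with arbitrary insertions.

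\subsection{Contiguity}
A non-resonant GKZ system does not change, up to isomorphism, when its parameter is translated by a lattice vector. This \emph{contiguity} is the reason why the perverse sheaves in \cite{SVdB} are parametrized by a torus. In Gromov--Witten theory the GKZ parameter is the ratio
\[
x=\lambda/z
\]
of the equivariant parameter $\lambda$ and the parameter $z$ of the quantum connection.

The shift operators of \cite{OP,BMO,MO,Iritani} replace $\lambda$ by $\lambda-z$. On small quantum cohomology they give a contiguity relation in $x$. On big quantum cohomology their degree in $\lambda$ is in general unbounded, so they have infinitely many coefficients. Our main observation is that, for a Calabi--Yau variety, this is repaired by composing with the flow of the Euler vector field.

\subsection{Finite generation}
Following \cite{BCOV}, Yamaguchi and Yau \cite{YY} predicted that the potentials $F_g$ of the quintic threefold are polynomials in finitely many series, which do not depend on $g$ and which generate a ring closed under differentiation. Such a ring is an analogue of the ring of quasi-modular forms, and one expects it to exist for every Calabi--Yau geometry (see \cite{Hosono,AMSY}).

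This has been proved in many examples. Among them are local $\mathbb P^2$ \cite{LP,CI}, other local toric surfaces \cite{FRZZ}, the quintic \cite{CGL,GJR}, $[\CC^n/\ZZ_n]$ and local $\mathbb P^{n-1}$ \cite{GT}, and $\mathbb P^2$ twisted by $\Oscr(3)$ \cite{Wang}. These proofs start from an explicit mirror, which supplies the generators.

\subsection{The setting}\label{sec:setting}
By a \emph{Calabi--Yau theory} we mean the $\CC^\ast$-equivariant Gromov--Witten theory attached to one of the following.
\begin{enumerate}
\item[(A)] A smooth variety $X$ with $c_1(X)=0$ which is projective over the affine variety $\Spec H^0(X,\Oscr_X)$, with a $\CC^\ast$-action contracting the latter to a point.
\item[(B)] An orbifold $[V/G]$ with $G\subset\SL(V)$ finite, with the scaling action.
\item[(C)] A smooth projective variety $Y$, twisted by the equivariant Euler class $e_\lambda(V)$ of a globally generated vector bundle $V$ with $c_1(V)=c_1(Y)$.
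\end{enumerate}
Such a theory has a state space with basis $\phi_1,\dots,\phi_N$ and a ring $\Oscr=\CC[[Q,t]]$ of functions on the big phase space, with derivations $\partial_1,\dots,\partial_N$. It has quantum multiplication matrices $C_a=\phi_a\star-$ and Gromov--Witten classes $\Omega_{g,n}$ in $H^\ast(\Mbar_{g,n})\otimes\Oscr$. See \S\ref{sec:notation}. In this introduction we put $\lambda=1$, which loses nothing by homogeneity.

\subsection{Main results}
The first result needs no further hypothesis.

\begin{theorem}\label{th:lax}
For every Calabi--Yau theory there are an integer $m$ and a matrix
\[
A(x)=\frac{A^{(0)}+A^{(1)}x+\dots+A^{(2m)}x^{2m}}{x^m(x-1)^m},\qquad A^{(k)}\in\Mat_N(\Oscr),
\]
such that $\det A(\infty)\neq0$ and
\begin{equation}\label{eq:lax}
\partial_aA(x)=(x-1)A(x)C_a-xC_aA(x)\qquad(1\le a\le N).
\end{equation}
\end{theorem}
Equation \eqref{eq:lax} says that the quantum connection $\partial_a+xC_a$ is compatible with the difference equation $y(x)=A(x)y(x-1)$. In the semisimple case the $C_a$ are rational functions of $A(\infty)$ (Remark \ref{rem:closed}). Then \eqref{eq:lax} is a closed system of algebraic differential equations for the entries of the $A^{(k)}$.

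To state the second result, let $t_I$ be any subset of the variables $t$. Put $\Oscr_I=\Oscr/(t_I)$ and let $K_I$ be an algebraic closure of $\Frac\Oscr_I$. The extreme choices give big and small quantum cohomology. We call the theory \emph{semisimple over $\Oscr_I$} if there is no odd cohomology and the quantum product is semisimple over $K_I$.

\begin{theorem}\label{th:fg}
Assume that a Calabi--Yau theory is semisimple over $\Oscr_I$. Then there is a finitely generated $\CC$-algebra $\Rscr\subset K_I$, stable under $\partial_a$ for $a\notin I$, such that
\[
\Omega_{g,n}(\phi_{a_1},\dots,\phi_{a_n})|_{t_I=0}\in H^\ast(\Mbar_{g,n})\otimes\Rscr
\]
for all $g,n$ with $2g-2+n>0$ and all $a_1,\dots,a_n$.
\end{theorem}
In particular $\Rscr$ contains the third derivatives of $F_0$, the first derivatives of $F_1$, every $F_g$ with $g\ge2$, and the series of ancestor invariants and Hodge integrals. Each of these satisfies, in each variable, an algebraic differential equation with constant coefficients. The order of this equation is bounded independently of the genus.

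\begin{corollary}\label{cor:examples}
The conclusion of Theorem \ref{th:fg} holds for every $I$ in the following cases.
\begin{enumerate}
\item $X$ is as in \textup{(A)} and the fixed points are isolated.
\item $[V/G]$, for any finite subgroup $G\subset\SL(V)$.
\item The total space of $K_Y$, where $Y$ is a Fano manifold with generically semisimple small quantum cohomology, for example a del Pezzo surface.
\end{enumerate}
\end{corollary}
The first case contains all smooth semi-projective toric Calabi--Yau varieties with a fixed point, the Hilbert schemes of points in the plane and the cotangent bundles of flag varieties. For these one takes a general contracting one-parameter subgroup of the torus.

There is also a consequence for compact varieties.

\begin{corollary}\label{cor:compact}
Let $Y$ be a smooth projective variety with generically semisimple big quantum cohomology. Let $Z\subset Y$ be the smooth zero locus of a regular section of a globally generated bundle $V$ with $c_1(V)=c_1(Y)$. Then the genus zero three-point functions of $Z$, with insertions and parameters restricted from $Y$, lie in a finitely generated differential $\CC$-algebra.
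\end{corollary}
Here $V$ need not be split or homogeneous.

\begin{example}
For $[\CC^2/\pm1]$ we have $N=2$. Let $t$ be the coordinate on the twisted sector and put the other coordinate equal to zero. Multiplication by the twisted class is $C=\left(\begin{smallmatrix}0&1\\1&f\end{smallmatrix}\right)$, for a series $f(t)$ with $f(0)=0$. Our construction gives $A=A_\infty+A_0/x+A_1/(x-1)$, and \eqref{eq:lax} becomes
\[
A_0'=-A_0C,\quad A_1'=-CA_1,\quad A_\infty'=-A_\infty C+[A_0+A_1,C],\quad [A_\infty,C]=0.
\]
At $t=0$ we have $A_\infty=1$ and $A_1=-A_0=\diag(0,1/4)$. The terms of order $t^2$ in the last equation give $f'(0)=-1$. This agrees with the known value $f=-2\tan(t/2)$, see \cite{BG}.
\end{example}

\subsection{Discussion}
\begin{itemize}
\item Dubrovin \cite{Dubrovin} showed that a semisimple Frobenius manifold with an Euler field is described by a finite dimensional isomonodromy problem. Equivariant theories have no Euler field at fixed $\lambda$, and the corresponding system found by Givental \cite[\S7]{Givental96} lives on an infinite dimensional Lie coalgebra. Theorem \ref{th:lax} restores finite dimensionality in the Calabi--Yau case. For local $\mathbb P^1$ a finite description was obtained in \cite{BCR} through Dubrovin's almost duality.
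\item The compatibility of the quantum connection with shift operators is well known. See the references above, and \cite{CV} for the joint system of a projective space. What we add is the correction by the Euler flow and the resulting bound on the degree.
\item We do not construct the SKMS itself. We obtain an affine variety $\Spec\Rscr$ with commuting vector fields, and the phase space maps to a formal leaf. We do not show that the leaf of small quantum cohomology gives rise to an algebraic moduli space, and we do not categorify its monodromy as in \cite{SVdB}. For compact varieties we treat only genus zero, and only those in Corollary \ref{cor:compact}.
\end{itemize}

\subsection{Outline of proof}
\begin{step}
We record the shift operator of each of the three kinds of theory in a common form (Proposition \ref{prop:shift}).
\end{step}
\begin{step}
We define $A(x)$ and factor it in two ways. One factorization bounds its finite poles, and the other shows that it is regular at infinity. Both use that the Novikov variables have degree zero. See \S\ref{sec:difference}.
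\end{step}
\begin{step}
We show that Givental's $R$-matrix diagonalizes the difference equation at $x=\infty$ (Proposition \ref{prop:diagonal}). The usual recursion for $R$ requires a new integration at every order, but the difference equation requires only division. This gives Theorem \ref{th:fg}.
\end{step}

\section{Notation and conventions}\label{sec:notation}
\subsection{The state space}
The state space is $H^{\rm ev}_{\CC^\ast}(X)$ in case (A), the equivariant orbifold cohomology in case (B), and $H^{\rm ev}(Y)[\lambda]$ in case (C). It is a free graded $\CC[\lambda]$-module. We halve all degrees, so $\deg\lambda=\deg z=1$. The degrees are then integers. In case (B) this uses $G\subset\SL(V)$.

Fix a homogeneous basis $(\phi_a)_a$, in case (C) taken from $H^{\rm ev}(Y)$. Write $|a|=\deg\phi_a$ and $\mu=\diag(|a|)_a$. In cases (A) and (C) we call $a$ a \emph{divisor index} if $|a|=1$. In case (B) there are no divisor indices. In case (A) let $F_{\min}$ be the fixed component with open attracting set. We normalize the $\phi_a$ of degree one so that they restrict to zero at a point of $F_{\min}$.

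\subsection{The phase space}
There is a variable $t_a$ for every index $a$ which is not a divisor index. The ring $\Oscr=\CC[[Q,t]]$ consists of series in the $t_a$ and in the $Q^d$, where $d$ is an effective curve class modulo torsion. It is a domain. We put $\partial_a=\partial/\partial t_a$, except for divisor indices, where $\partial_aQ^d=(\phi_a\cdot d)Q^d$. By the \emph{coefficients} of a series we mean those of the monomials in $Q,t$.

The classes $\Omega_{g,n}$ are the Gromov--Witten classes summed over all degrees and over all additional insertions of $\sum t_a\phi_a$. They form a cohomological field theory (CohFT) with unit. By the divisor equation we have, for every $a$,
\begin{equation}\label{eq:derivative}
\partial_a\Omega_{g,n}(-)=\pi_\ast\Omega_{g,n+1}(-,\phi_a),
\end{equation}
where $\pi$ forgets the last marking.

\subsection{The fundamental solution}
Let $M(t;\lambda,z)$ be the standard fundamental solution, defined by two-point descendant invariants as in \cite[\S2.4]{Iritani}. We suppress $Q$ from the notation. The coefficients of $M$ are rational in $(\lambda,z)$, and $M=1$ at $Q=t=0$. In case (C) they lie in $\CC[\lambda,z^{-1}]$, since $V$ is convex. We have
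\begin{equation}\label{eq:qde}
z\partial_aM=MC_a-\xi_aM,
\end{equation}
where $\xi_a=\xi_a(\lambda)$ is the matrix of $\phi_a\cup-$ for a divisor index, and $\xi_a=0$ otherwise.

Put $s\cdot t=(s^{1-|a|}t_a)_a$. The Calabi--Yau condition says that $\deg Q^d=0$. So the dimension axiom gives
\begin{equation}\label{eq:homogeneous}
M(s\cdot t;s\lambda,sz)=s^{-\mu}M(t;\lambda,z)s^{\mu},\qquad \xi_a(s\lambda)=s\,s^{-\mu}\xi_a(\lambda)s^\mu.
\end{equation}

\section{The shift operator}
\subsection{Statement}
\begin{proposition}\label{prop:shift}
For every Calabi--Yau theory there are $e\in\ZZ$ and a matrix $\Delta(\lambda,z)$ over $\CC(\lambda,z)[Q]$, with $\Delta_{ij}$ homogeneous of degree $e+|j|-|i|$, such that the following holds. Put
\[
S(t;\lambda,z)=M(t;\lambda,z)^{-1}\Delta(\lambda,z)M(t;\lambda-z,z).
\]
\begin{enumerate}
\item $z\partial_a\Delta=\Delta\,\xi_a(\lambda-z)-\xi_a(\lambda)\Delta$ for all $a$.
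\item $\det\Delta=Q^\beta r(\lambda,z)$, where $r$ has no zero or pole along $z=0$.
\item The coefficients of $S$ have no pole along $z=0$.
\item For some $l$, all coefficients of $\lambda^lS(0;\lambda,z)$ lie in $\CC[\lambda,z]$.
\end{enumerate}
\end{proposition}

\subsection{Proof in case (A)}
This is a restatement of results of Iritani. Let $F$ be a fixed component. Write the equivariant Chern roots of its normal bundle as $\delta_j+\alpha_j\lambda$ with $0\ne\alpha_j\in\ZZ$. Let $\mathcal S$ be the operator on localized equivariant cohomology which acts on $H^\ast(F)\otimes\CC(\lambda,z)$ by
\[
Q^{d_F}\prod_j\frac{\prod_{c\le0}(\delta_j+\alpha_j\lambda+cz)}{\prod_{c\le-\alpha_j}(\delta_j+\alpha_j\lambda+cz)}\;e^{-z\partial_\lambda}.
\]
Here $d_F$ is the difference of the section classes of $F$ and $F_{\min}$. For a divisor index $a$, the restriction of $\phi_a$ to a point of $F$ is $-(\phi_a\cdot d_F)\lambda$. By \cite[Theorem 3.14, Remark 3.10]{Iritani}, $M^{-1}\mathcal SM$ is the shift operator of big quantum cohomology, and it is defined without localization in $\lambda$ or $z$.

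In the basis $(\phi_a)_a$ write $\mathcal S=\Delta e^{-z\partial_\lambda}$. Then $M^{-1}\mathcal SM=Se^{-z\partial_\lambda}$, which gives (3) and (4). The stated property of $d_F$ says that $\mathcal S$ commutes with $z\partial_a+\xi_a$, which is (1). Property (2) is clear from the formula. Finally, the factor attached to $F$ has degree $\sum_j\alpha_j$. This does not depend on $F$, because the equivariant first Chern class of $X$ is a multiple of $\lambda$. \qed

\subsection{Proof in cases (B) and (C)}
These are twisted theories of $BG$ and of $Y$, by the classes $e_\lambda(V)^{\epsilon}$ with $\epsilon=-1$ and $\epsilon=1$ respectively. On each sector let $\delta_j$ be the Chern roots of $V$ and let $f_j\in[0,1)$ be the corresponding ages. So $\delta_j=0$ in case (B) and $f_j=0$ in case (C). Define
\[
\Delta=\prod_j(\lambda+\delta_j-f_jz)^{-\epsilon}.
\]
Homogeneity, (1) and (2) are clear. In case (B) we have $S(0)=\Delta$, which gives (4). In case (C), (4) follows from (3), because $M^{\pm1}$ has coefficients in $\CC[\lambda,z^{-1}]$. It remains to prove (3).

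Let $M_s$ be the fundamental solution for the twist by $\exp(\sum_{k\ge0}s_k\ch_k)$. Put
\[
b_k=\sum_j\frac{z(-z)^k}{(k+1)!}B_{k+1}(f_j-\delta_j/z),
\]
where $B_k$ is the Bernoulli polynomial. The quantum Riemann--Roch theorem \cite{CG,Tseng} (see \cite[\S4]{CCIT} for this normalization) says that, after $z\mapsto-z$, the operator $\exp(\sum s_kb_k/z)$ maps the untwisted Lagrangian cone to the twisted one. Hence it maps tangent spaces to tangent spaces. This means that
\[
M_s(t)=\exp\Bigl(\sum_ks_kb_k/z\Bigr)M_0(\sigma)L
\]
for a formal change of variables $\sigma=\sigma(s,Q,t)$ and an invertible matrix $L$ over $\CC[z][[s,Q,t]]$. Since $zM_0^{-1}\partial_{s_k}M_0(\sigma)$ is a quantum multiplication, we find that
\begin{equation}\label{eq:positive}
M_s^{-1}(z\partial_{s_k}M_s-b_kM_s)\quad\text{contains no negative powers of $z$.}
\end{equation}

The coefficients in \eqref{eq:positive} are polynomials in $e^{\pm s_0},s_1,s_2,\dots,z^{\pm1}$. So we may specialize to $s_k=\epsilon\,\partial_\lambda^k\log\lambda$, for which $M_s=M$. Put
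\[
\Phi=\sum_ks_k(\lambda)b_k/z,\qquad \mathcal D=z\partial_\lambda-z(\partial_\lambda\Phi).
\]
The operator $\mathcal D$ lowers the degree in $\lambda$, so $\exp(-\mathcal D)$ converges $\lambda^{-1}$-adically. By \eqref{eq:positive}, $M^{-1}\mathcal DM$ preserves the vectors with coefficients in $\CC[z](\!(\lambda^{-1})\!)$. Hence so does $M^{-1}\exp(-\mathcal D)M$.

We have $\exp(-\mathcal D)=\exp(\Phi(\lambda)-\Phi(\lambda-z))e^{-z\partial_\lambda}$. Write $u=-z\partial_\lambda$ and $y_j=f_j-\delta_j/z$. The generating function of the Bernoulli polynomials gives
\[
\Phi=\epsilon\sum_j\Bigl(\frac{e^{y_ju}}{e^u-1}-\frac1u\Bigr)\log\lambda .
\]
Therefore
\[
\Phi(\lambda)-\Phi(\lambda-z)=(1-e^u)\Phi=\epsilon\sum_j\Bigl(\frac{e^u-1}{u}\log\lambda-\log(\lambda+\delta_j-f_jz)\Bigr).
\]
So $\exp(-\mathcal D)$ is $\Delta e^{-z\partial_\lambda}$ times a power of $\lambda$ and a scalar series $1+O(z/\lambda)$. It follows that the expansions of the coefficients of $S$ in $z/\lambda$ contain no negative powers of $z$. These coefficients are homogeneous rational functions, so (3) holds. \qed

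\section{The difference equation}\label{sec:difference}
\subsection{Definition}
From now on $\lambda=1$ and $z=1/x$. Put
\[
\rho=1-z=\frac{x-1}{x},\qquad M(t,x)=M(t;1,1/x),\qquad \Gamma(x)=\Delta(1,1/x)\rho^{-\mu}.
\]
We define
\begin{equation}\label{eq:defA}
A(t,x)=M(t,x)^{-1}\,\Gamma(x)\,M(t,x-1).
\end{equation}
Its coefficients are rational functions of $x$.

By \eqref{eq:qde} we have $\partial_aM(t,x)=x(MC_a-\xi_aM)$. By Proposition \ref{prop:shift}(1) and \eqref{eq:homogeneous} we have $\partial_a\Gamma=(x-1)\Gamma\xi_a-x\xi_a\Gamma$. When we differentiate \eqref{eq:defA} the terms containing $\xi_a$ cancel, and we obtain \eqref{eq:lax}.

\subsection{The finite poles}
Put $P(t,x)=M(t,x)^{-1}M(0,x)$. Then $P(0,x)=1$ and $\partial P/\partial t_a=-xC_aP$. By induction on the order in $t$, the coefficients of $P^{\pm1}$ are polynomials in $x$.

\begin{lemma}\label{lem:finite}
There is an integer $m$ such that all coefficients of $x^m(x-1)^mA$ are polynomials in $x$.
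\end{lemma}
\begin{proof}
We have
\[
A(t,x)=P(t,x)A(0,x)P(t,x-1)^{-1},
\]
so it is enough to treat $t=0$. Note that $z/\rho=1/(x-1)$. Thus \eqref{eq:homogeneous} gives
\begin{equation}\label{eq:SM}
S(t;1,1/x)=M(t,x)^{-1}\,\Gamma(x)\,M(\rho^{-1}\cdot t,x-1)\,\rho^{\mu}.
\end{equation}
In particular $A(0,x)=S(0;1,1/x)\rho^{-\mu}$.

Since $\deg Q^d=0$, every coefficient of $S_{ij}(0;\lambda,z)$ is homogeneous of the same degree $e+|j|-|i|$. By Proposition \ref{prop:shift}(4) it becomes a polynomial in $1/x$ of degree at most $l+e+|j|-|i|$. The matrix $\rho^{-\mu}$ has poles only at $x=1$. The lemma follows.
\end{proof}

\subsection{The point at infinity}
\begin{lemma}\label{lem:infinity}
The coefficients of $A$ are regular at $x=\infty$.
\end{lemma}
\begin{proof}
Consider the parallel transport along the Euler flow,
\[
\Pi(s)=M(s\cdot t,x-1)^{-1}M(t,x-1)=P(s\cdot t,x-1)P(t,x-1)^{-1}.
\]
By \eqref{eq:SM} we have
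\[
A(t,x)=S(t;1,1/x)\,\rho^{-\mu}\,\Pi(\rho^{-1}).
\]
The first factor is regular at infinity by Proposition \ref{prop:shift}(3), and the second one clearly is.

The coefficients of $\Pi(s)$ lie in $\CC[s^{\pm1},x]$. We have $\Pi(1)=1$ and
\[
s\partial_s\Pi=-(x-1)U(s\cdot t)\Pi,\qquad U=\sum_a(1-|a|)t_aC_a,
\]
where $U$ does not depend on $x$. By induction $(\partial_s^k\Pi)(1)$ has degree at most $k$ in $x$. Since $\rho^{-1}=1+1/(x-1)$, Taylor's formula gives
\[
\Pi(\rho^{-1})=\sum_{k\ge0}\frac{(\partial_s^k\Pi)(1)}{k!\,(x-1)^k}.
\]
For a fixed coefficient the degrees of the numerators are bounded, so the sum converges in $\CC(\!(1/x)\!)$. Every term lies in $\CC[[1/x]]$, and hence so does the sum.
\end{proof}

\subsection{Proof of Theorem \ref{th:lax}}
By Lemmas \ref{lem:finite} and \ref{lem:infinity}, all coefficients of $x^m(x-1)^mA$ are polynomials of degree at most $2m$. We have already checked \eqref{eq:lax}. By \eqref{eq:defA} and Proposition \ref{prop:shift}(2), the coefficient of $Q^\beta$ in $\det A$ is $r(1,1/x)\det\rho^{-\mu}$. It does not vanish at $x=\infty$, so $\det A(\infty)\ne0$. \qed

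\section{The $R$-matrix}
In this section we assume that the theory is semisimple over $\Oscr_I$. We work in the ring $\Bscr=K_I[[t_I]]\supset\Oscr$, to which all the $\partial_a$ extend.

\subsection{Reminder on the Givental--Teleman theorem}
Over $\Bscr$ the quantum product has an orthonormal basis $(\psi_i)_i$ consisting of multiples of the primitive idempotents. Let $\Psi$ be the matrix with columns $\psi_i$. Write
\[
1=\sum_i\varepsilon_i\psi_i,\qquad C_a\Psi=\Psi p_a,\qquad p_a=\diag(p_{a,i})_i.
\]
The $\varepsilon_i$ are units, and
\begin{equation}\label{eq:p}
p_{a,i}=\varepsilon_i^{-1}(\Psi^{-1}\phi_a)_i.
\end{equation}
If $i\ne j$ then $p_{a,i}\ne p_{a,j}$ for some $a$.

\begin{theorem}[\cite{Givental01,Teleman}, see also \cite{PPZ,Janda}]\label{th:teleman}
There is a series $R(z)=1+R_1z+\cdots$ in $\Mat_N(\Bscr)[[z]]$ with the following properties.
\begin{enumerate}
\item $\Omega$ is obtained from its degree zero part by the Givental action of $R$. In particular every $\Omega_{g,n}(\phi_{a_1},\dots,\phi_{a_n})$ is a polynomial, with coefficients in $H^\ast(\Mbar_{g,n})$, in the $\varepsilon_i^{\pm1}$ and the entries of $\Psi^{-1}$ and of the $R_k$.
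\item $z\partial_a(\Psi R)+\Psi Rp_a=C_a\Psi R$ for all $a$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem is usually stated for the formal shift of a semisimple CohFT over an algebraically closed field, and $R$ is uniquely determined by (1). To obtain the above form, apply it to $\Omega|_{t_I=0}$ over $K_I$. By \eqref{eq:derivative} the formal shift is the image of $\Omega$ under the Taylor map $\Bscr\to K_I[[s_1,\dots,s_N]]$. This map sends $\partial_a$ to $\partial/\partial s_a$, and it has a left inverse given by $s_a=0$ for $a\notin I$. By uniqueness the $R$-matrix of the shift lies in its image.
\end{remark}

\subsection{Diagonalization}
Put $Z(x)=R(-1/x)=\sum_kZ_kx^{-k}$ and $Y(x)=\Psi Z(x)$. Theorem \ref{th:teleman}(2) becomes
\begin{equation}\label{eq:Y}
\partial_aY=x(Yp_a-C_aY).
\end{equation}
We expand all functions of $x$ at infinity.

\begin{proposition}\label{prop:diagonal}
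We have
\begin{equation}\label{eq:diagonal}
A(x)Y(x-1)=Y(x)\,W\,d(x).
\end{equation}
Here $W=\diag(w_i)_i$ for distinct units $w_i\in\Bscr$ satisfying $\partial_aw_i=-p_{a,i}w_i$, and $d(x)$ is a diagonal matrix over $\CC[[1/x]]$ with $d(\infty)=1$.
\end{proposition}
\begin{proof}
Put $D=Y(x)^{-1}A(x)Y(x-1)\in\Mat_N(\Bscr)[[1/x]]$. From \eqref{eq:lax} and \eqref{eq:Y} we get $\partial_aD=(x-1)Dp_a-xp_aD$. In other words
\[
\partial_aD_{ij}=\bigl(x(p_{a,j}-p_{a,i})-p_{a,j}\bigr)D_{ij}.
\]
Let $i\neq j$ and choose $a$ with $p_{a,i}\ne p_{a,j}$. If $D_{ij}\ne0$ then the right-hand side has higher degree in $x$ than the left-hand side. So $D$ is diagonal.

Put $w_i=D_{ii}(\infty)$. These are the eigenvalues of $A(\infty)$, so they are non-zero. They satisfy $\partial_aw_i=-p_{a,i}w_i$, and therefore they are distinct. The same equations for $a\in I$ show that $w_i$ does not vanish at $t_I=0$. So $w_i$ is a unit.

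Finally $D_{ii}/w_i$ is killed by every $\partial_a$. It lies in $\CC[[1/x]]$ by Lemma \ref{lem:constants} below.
\end{proof}

\begin{remark}\label{rem:closed}
Since the $w_i$ are distinct, the matrices commuting with $A(\infty)$ are exactly the quantum multiplications. So $C_a$ is the unique solution of the linear equations $[A(\infty),C_a]=0$ and $C_a1=\phi_a$. It is thus a rational function of $A(\infty)$.
\end{remark}

\section{Finite generation}
\subsection{The recursion}
\begin{lemma}\label{lem:recursion}
Let $K\supset\CC$ be a field and let $\Rscr_0\subset K$ be a $\CC$-subalgebra. Consider an identity
\[
B(x)Z(x-1)=Z(x)\,W\,d(x)
\]
in $\Mat_N(K)[[1/x]]$, where $Z=1+\sum_{k\ge1}Z_kx^{-k}$. Assume the following.
\begin{enumerate}
\item $B=W+B_1/x+\cdots$ lies in $\Mat_N(\Rscr_0)[[1/x]]$.
\item $W=\diag(w_i)_i$, and the $w_i$ and the non-zero $w_i-w_j$ are units in $\Rscr_0$.
\item $d=1+\diag(\nu_i)_i/x+\cdots$ is a diagonal matrix over $\CC[[1/x]]$.
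\end{enumerate}
Then the entries of all the $Z_k$ generate a finitely generated $\Rscr_0$-algebra. If the $w_i$ are distinct then they lie in $\Rscr_0$.
\end{lemma}
\begin{proof}
Let $k_0$ be the largest positive integer of the form $\nu_j-\nu_i$ with $w_i=w_j$. Put $k_0=0$ if there is none, as happens when the $w_i$ are distinct. Adjoin the entries of $Z_1,\dots,Z_{k_0}$ to $\Rscr_0$. We show by induction on $k>k_0$ that $Z_k$ has entries in $\Rscr_0$.

The terms in $x^{-k}$ show that $[W,Z_k]$ has entries in $\Rscr_0$. So $(Z_k)_{ij}\in\Rscr_0$ whenever $w_i\ne w_j$.

Now let $w_i=w_j$ and write $\nu=\diag(\nu_i)_i$. We have $(x-1)^{-k}=x^{-k}+kx^{-k-1}+\cdots$. So the terms in $x^{-k-1}$ give
\[
[W,Z_{k+1}]+kWZ_k+B_1Z_k-Z_kW\nu\in\Mat_N(\Rscr_0).
\]
The $(i,j)$ entry of the commutator is zero. In $(B_1Z_k)_{ij}=\sum_l(B_1)_{il}(Z_k)_{lj}$, the terms with $w_l\ne w_j$ lie in $\Rscr_0$ by the previous paragraph. For the other terms we use the equation in degree $x^{-1}$, which is $[W,Z_1]+B_1=W\nu$. It gives $(B_1)_{il}=\delta_{il}w_i\nu_i$ if $w_l=w_i$. Altogether
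\[
w_i(k+\nu_i-\nu_j)(Z_k)_{ij}\in\Rscr_0.
\]
Since $k>k_0$, the factor in front is a unit.
\end{proof}

\subsection{Proof of Theorem \ref{th:fg}}
Let $\tilde\Rscr\subset\Frac\Bscr$ be the $\CC$-algebra generated by the entries of $A^{(0)},\dots,A^{(2m)}$ and $\Psi^{\pm1}$, together with
\[
\varepsilon_i^{-1},\qquad w_i^{\pm1},\qquad (w_i-w_j)^{-1}\quad(i\ne j).
\]
This is a finite set of generators. Apply Lemma \ref{lem:recursion} to \eqref{eq:diagonal}, with $B=\Psi^{-1}A\Psi$. It shows that $\tilde\Rscr$ contains the entries of all the $R_k$.

The algebra $\tilde\Rscr$ is stable under every $\partial_a$. Indeed by \eqref{eq:p} it contains the entries of $p_a$ and $C_a$. So it contains the derivatives of the $A^{(k)}$ by \eqref{eq:lax}, and those of the $w_i$ by Proposition \ref{prop:diagonal}. By \eqref{eq:Y} we have $\partial_a\Psi=\Psi[Z_1,p_a]$. The remaining generators are built from these by taking inverses.

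If $I=\emptyset$ then $\Bscr=K_I$, and by Theorem \ref{th:teleman}(1) we may take $\Rscr=\tilde\Rscr$.

In general let $E\subset K_I$ be the field generated by the restrictions to $t_I=0$ of the elements of $\tilde\Rscr\cap\Bscr$. It is stable under $\partial_a$ for $a\notin I$. It has finite transcendence degree over $\CC$, since algebraic relations survive restriction. Restrict \eqref{eq:diagonal} to $t_I=0$. The $w_i$ remain non-zero, although some may become equal. By Lemma \ref{lem:recursion} there is a finitely generated subalgebra of $E$ which contains the restrictions of the $\varepsilon_i^{\pm1}$ and of the entries of $\Psi^{-1}$ and of all the $R_k$. By Lemma \ref{lem:closure} below it lies in a finitely generated differential subalgebra $\Rscr$. We conclude by Theorem \ref{th:teleman}(1). \qed

\subsection{Supporting lemmas}
\begin{lemma}\label{lem:constants}
An element of $K_I[[t_I]]$ which is killed by all the $\partial_a$ lies in $\CC$.
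\end{lemma}
\begin{proof}
Such an element lies in $K_I$. The coefficients of its minimal polynomial over $\Frac\Oscr_I$ are also killed by the $\partial_a$. So it is enough to treat a non-zero quotient $f/h$ with $f,h\in\Oscr_I$.

Order the monomials first by their total degree, using an ample class for $Q$, and then lexicographically. Every non-zero series has a lowest monomial. The operators $t_a\partial_a$, together with the $\partial_a$ for divisor indices, act on distinct monomials by distinct characters. They kill $f/h$, so $f$ and $h$ have the same lowest monomial. Choose $c\in\CC$ such that this monomial does not occur in $f-ch$. Applying the same argument to $(f-ch)/h$ shows that $f=ch$.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $E$ be a field of finite transcendence degree over $\CC$ with finitely many $\CC$-linear derivations. Every finite subset of $E$ lies in a finitely generated $\CC$-subalgebra which is stable under the derivations.
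\end{lemma}
\begin{proof}
Enlarge the subset to a finite set $\Sigma$ containing a transcendence basis. Let $L$ be the field generated by $\Sigma$ and its first derivatives. The derivations map $\CC(\Sigma)$ into $L$. By differentiating minimal polynomials over $\CC(\Sigma)$ we see that they preserve $L$. Let $y_1,\dots,y_n$ be the given generators of $L$, and let $h\in\CC[y]$ be a common denominator of their derivatives. Then $\CC[y,1/h]$ has the required property.
\end{proof}

\section{Applications}
\subsection{Proof of Corollary \ref{cor:examples}}
Semisimplicity means that the discriminant of the trace form is non-zero. So it is enough to check it at $t=0$.

In (1) the algebra at $Q=t=0$ is $H^\ast_{\CC^\ast}(X)|_{\lambda=1}$. By localization it is a product of copies of $\CC$, and there is no odd cohomology. In (2) the algebra at $t=0$ and $\lambda=1$ is the centre of the group algebra of $G$. In (3) we let $\CC^\ast$ scale the fibres of $K_Y$, which is an instance of (A), and we use Lemma \ref{lem:twist} below. For del Pezzo surfaces see \cite{BM}. \qed

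\begin{lemma}\label{lem:twist}
If the quantum cohomology of $Y$ is semisimple over $\Oscr_I$ then so is the theory \textup{(C)}. If $Y$ is Fano then the same holds for the total space of $K_Y$.
\end{lemma}
\begin{proof}
In both cases the quantum product in degree $d$ is obtained from that of $Y$ by inserting the equivariant Euler class of a vector bundle of rank $c_1(Y)\cdot d$. Replace $Q^d$ by $\lambda^{-c_1(Y)\cdot d}Q^d$. The structure constants then have coefficients in $\CC[\lambda^{-1}]$, and at $\lambda^{-1}=0$ they are those of $Y$. So the discriminant is non-zero. By homogeneity it is non-zero at $\lambda=1$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:compact}}
By Lemma \ref{lem:twist}, Theorem \ref{th:fg} applies to the theory (C) with $I=\emptyset$. Let $n$ be the transcendence degree of $\Rscr$. We now restore the variable $\lambda$.

The twisted three-point functions and their derivatives are homogeneous elements of $\CC[\lambda][[Q,t]]$. By the functoriality of virtual classes for convex bundles \cite{KKP}, their values at $\lambda=0$ are the corresponding functions for $Z$. Here curve classes in $Z$ are recorded by their images in $Y$.

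Let $f_0,\dots,f_n$ be any $n+1$ of these twisted functions. There is a non-zero polynomial $F$ over $\CC$ which vanishes on the $f_i|_{\lambda=1}$. By homogeneity
\[
F(\lambda^{-\deg f_0}f_0,\dots,\lambda^{-\deg f_n}f_n)=0.
\]
Give the $i$-th variable of $F$ the weight $\deg f_i$, and let $F^{\rm top}\neq0$ be the part of highest weight. Taking the lowest power of $\lambda$ shows that $F^{\rm top}$ vanishes on the $f_i|_{\lambda=0}$. So the differential field generated by the three-point functions of $Z$ has transcendence degree at most $n$. Now apply Lemma \ref{lem:closure}. \qed

\end{document}
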